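\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{conj}{Conjecture}
\numberwithin{equation}{section}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\gexp}{gexp}
\newcommand{\Alex}{\mathrm{Alex}}
\newcommand{\R}{\mathbb R}
\newcommand{\m}{\mathfrak m}
\newcommand{\cC}{\mathcal C}

\begin{document}

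\title{Volume, scalar curvature and upper curvature bounds in Alexandrov geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a non-collapsed limit of closed manifolds with a lower sectional curvature bound has curvature bounded above if and only if the weak limit of the scalar curvatures has bounded density. We also prove that a compact Alexandrov space whose $r$-balls have relative volume deficit $O(r^2)$ is a Riemannian manifold of bounded curvature. Consequently, for non-collapsed manifolds with a lower curvature bound, pinching in $L^1$ can be upgraded to pointwise pinching in every dimension. As an application, a closed $4$-manifold with $\sec\ge1$ and $\vol>(\pi^2/6-\epsilon)\chi$ is diffeomorphic to $\mathbb S^4$, $\mathbb{RP}^4$ or $\mathbb{CP}^2$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

In this paper we ask when a space with a lower curvature bound also has an upper one. Volume is a natural place to look for an answer. At a regular point $p$ of a nonnegatively curved Alexandrov space, the gradient exponential map is a $1$-Lipschitz map from the Euclidean $r$-ball onto $B_r(p)$. By N.~Li's Lipschitz-Volume rigidity \cite{Li}, the ball is flat if this map loses no volume. We show that a relative loss of order $r^2$ forces the curvature to be bounded. For limits of manifolds, we show that the loss is controlled by the weak limit of the scalar curvature.

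The classical convergence theorems with integral hypotheses require curvature bounds in $L^q$ with $q>n/2$, or smallness in $L^{n/2}$ (see \cite{An}, \cite{Yang}, \cite{PW}). Below the critical exponent, one usually obtains only a bound on the dimension of the singular set \cite{CCT}. Our hypothesis is not a bound on any norm along the sequence. It allows all the curvature to concentrate on sets whose volume tends to zero.

To state the results, let $M_i$ be closed $n$-manifolds with $\sec\ge\kappa$ which converge to a compact $n$-dimensional space $X$. We call such a sequence a {\it smoothing} of $X$. Lebedeva and Petrunin \cite{LP} proved that the measures $\scal_{M_i}\cdot\vol$ converge weakly to a measure $\m_X$ which depends only on $X$.

\begin{thmA}[Upper curvature bound]
Let $M_i$ be a smoothing of $X$ with $\sec\ge\kappa$. The following are equivalent.
\begin{enumerate}
\renewcommand{\labelenumi}{(A.\arabic{enumi})}
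\item $\m_X\le S\cdot\vol$ for some constant $S$.
\item There is $\Lambda$ such that $\vol B_r(p)\ge(1-\Lambda r^2)\,\omega_nr^n$ for all $p\in X$ and $r>0$.
\item $X$ is a closed $C^{1,\alpha}$ Riemannian manifold of bounded curvature.
\end{enumerate}
In this case $M_i$ is diffeomorphic to $X$ for large $i$, and $X$ has curvature at most
$$\bar\kappa=\kappa+\tfrac12\big(S-n(n-1)\kappa\big)$$
in the sense of Alexandrov.
\end{thmA}

The value $\bar\kappa$ is attained by $\mathbb S^2\times T^{n-2}$ with $\kappa=0$. One of the implications does not need a smoothing.

\begin{thmB}[Volume criterion]
Every compact $n$-dimensional Alexandrov space which satisfies {\rm(A.2)} is a closed $C^{1,\alpha}$ Riemannian manifold of bounded curvature.
\end{thmB}

Let $\mathcal M=\mathcal M(n,\kappa,D,v)$ be the class of closed $n$-manifolds with $\sec\ge\kappa$, $\diam\le D$ and $\vol\ge v>0$. In this class, a bound on the scalar curvature averaged at one small scale can replace a pointwise upper bound on sectional curvature.

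\begin{cor}\label{cor.scale}
Given $\mathcal M$, $S$ and $\delta>0$, there is $\epsilon>0$ with the following property. Let $M\in\mathcal M$, and suppose that for some $r\le\epsilon$ the mean value of $\scal$ on every $r$-ball is at most $S$. Then $M$ carries a smooth metric, $\delta$-close to the given one in the Gromov-Hausdorff sense, with $\kappa-\delta\le\sec\le\bar\kappa+\delta$.
\end{cor}

\begin{cor}[$L^1$-pinching]\label{cor.pinch}
Given $\mathcal M$, $a\le b$ and $\delta>0$, there is $\epsilon>0$ with the following property. If $M\in\mathcal M$ and
$$\int_M(K_{\max}-b)_++(a-K_{\min})_+<\epsilon,$$
then $M$ carries a smooth metric, $\delta$-close to the given one in the Gromov-Hausdorff sense, with $a-\delta\le\sec\le b+\delta$.
\end{cor}

In particular, the quarter-pinching theorem and the asphericity of nonpositively curved manifolds survive errors that are small in $L^1$ (Corollary \ref{cor.classical}).

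Errors of this kind arise when an integral inequality is almost an equality. It was recently proved in \cite{VE} that a closed $4$-manifold with $\sec\ge1$ and $\vol>\pi^2\chi/6$ is diffeomorphic to $\mathbb S^4$ or $\mathbb{RP}^4$. The constant is attained by the Fubini-Study metric. Theorem A lets us pass below this constant, with no upper curvature assumption.

\begin{thmC}
There is $\epsilon>0$ such that every closed $4$-manifold with
$$\sec\ge1\qquad\text{and}\qquad\vol M>\Big(\frac{\pi^2}{6}-\epsilon\Big)\chi(M)$$
is diffeomorphic to $\mathbb S^4$, $\mathbb{RP}^4$ or $\mathbb{CP}^2$.
\end{thmC}

The constants $\epsilon$ above come from compactness arguments and are not effective. We also do not treat collapsing sequences, for which we expect the following.

\begin{conj}
{\it Corollary \ref{cor.pinch} holds without the lower volume bound, if the integral is replaced by its mean value.}
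\end{conj}

The proof rests on two estimates, both of which must be linear in the error. The first is a reverse Bishop inequality (Proposition \ref{prop.reverse}). The difficulty here is the cut locus, where volume is lost in a way that Jacobi fields do not detect. We use Bochner's formula to show that, in an almost Euclidean ball, this loss is bounded by a potential of the scalar curvature. Petrunin \cite{Pet09} applied Bochner's formula to semiconcave functions to estimate curvature integrals from above; we use it in the opposite direction. The second estimate bounds the distortion of the gradient exponential map by the volume deficit (Lemma \ref{lem.linear}). Linear relations between volume ratios and bi-Lipschitz constants were obtained by Jiang and Li \cite{JL}. We give a direct proof of the form that we need, and combine it with the reconstruction theorem of \cite{FIKLN}.

The paper has five sections. {\it Section 1} contains definitions, a fuller version of Theorem A, and examples. {\it Section 2} collects the results that we quote. We prove (A.1)$\Rightarrow$(A.2) in {\it Section 3}, and finish the proofs of Theorems A and B in {\it Section 4}. The corollaries and Theorem C are proved in {\it Section 5}.

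\medskip
{\bf Conventions and Notations}
\begin{itemize}
\item All spaces are connected and have dimension $n\ge2$.
\item $\Alex^n(\kappa)$: the class of complete $n$-dimensional Alexandrov spaces with curvature $\ge\kappa$. A point is {\it regular} if its tangent cone is $\R^n$.
\item $|xy|$: the distance. $B_r(p)$: the open ball. $B^n_r$: the open $r$-ball about $0\in\R^n$.
\item $\vol$: the $n$-dimensional Hausdorff measure, and $\omega_n=\vol B_1^n$.
\item $\theta_p(r)=\vol B_r(p)/(\omega_nr^n)$: the volume ratio.
\item $K_{\max}$, $K_{\min}$: the largest and smallest sectional curvatures at a point.
\item $C$: a positive constant depending only on $n$, which may change from line to line. $O(\delta)$ is a quantity bounded in absolute value by $C\delta$.
\end{itemize}

\section{Upper curvature bounds and examples}

We also use the word smoothing for a pointed sequence of complete $n$-manifolds, with a common lower sectional curvature bound, whose limit has dimension $n$.

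A {\it manifold of bounded curvature} is a closed smooth manifold with a Riemannian metric which lies in $W^{2,q}$ for every $q<\infty$ and whose curvature tensor is essentially bounded. Such a metric is $C^{1,\alpha}$ for all $\alpha<1$. By the work of Berestovskii and Nikolaev \cite{BN}, these are the compact Alexandrov spaces without boundary whose curvature is bounded on both sides.

A {\it curvature condition} is a closed, convex, $O(n)$-invariant set $\cC$ of algebraic curvature tensors on $\R^n$. Examples are $\{a\le\sec\le b\}$ and $\{\Ric=cg\}$. We prove Theorem A in the following form.

\begin{thm}\label{thm.main}
Let $M_i$ be a smoothing of a compact space $X$. Then {\rm(A.1)--(A.3)} are equivalent. If they hold, then
\begin{enumerate}
\item $M_i$ is diffeomorphic to $X$ for large $i$;
\item $\m_X=\scal_X\cdot\vol$;
\item if $\cC$ is a curvature condition and $\int_{M_i}\dist(\Rm,\cC)\to0$, then $\Rm_X\in\cC$ almost everywhere.
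\end{enumerate}
\end{thm}

Here is an outline of the proof. At a point where $X$ is almost Euclidean at scale $R$, we show that
$$1-\theta_p(R)\le C\Big(|\kappa|R^2+\int_{B_{3R}(p)}|py|^{2-n}\,d|\m_X|(y)\Big).$$
We first apply this estimate to tangent cones. Under (A.1) it shows that they are flat near their regular points, and dimension reduction then excludes singular points. We next apply it to $X$ itself, which gives (A.2). From (A.2) we deduce that every $r$-ball is $O(r^3)$-close to a Euclidean ball. This is the precision needed to approximate $X$ by manifolds with uniformly bounded curvature.

The following examples explain the hypotheses.

\begin{example}[Concentration of curvature]
Approximate the unit sphere in $\R^{n+1}$ by boundaries of convex polytopes, and round these off near the faces of codimension two. The resulting smoothing satisfies (A.1). Its curvature is supported on sets whose volume tends to $0$, so its $L^q$-norms tend to infinity for every $q>1$.
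\end{example}

\begin{example}[Ricci bounds]
Ricci-flat metrics on a K3 surface can converge to the orbifold $T^4/\{\pm1\}$. The scalar curvatures vanish and the limit is singular. Thus the lower sectional bound in Theorem A cannot be replaced even by a two-sided Ricci bound.
\end{example}

\begin{example}[The exponent]
Let $0<\beta<2$. Consider a closed surface which is smooth away from one point, and near that point has the metric $d\rho^2+(\rho-\rho^{3-\beta})^2d\varphi^2$. Its curvature grows like $\rho^{-\beta}$. By Corollary \ref{cor.limit}, $1-\theta_p(r)$ is at most a constant times $r^{2-\beta}$. Hence the exponent $2$ in Theorem B cannot be lowered.
\end{example}

\begin{example}[Averaged deficit]
For $n\ge3$, the integral of $1-\theta_p(r)$ over the flat orbifold $T^n/\{\pm1\}$ has order $r^n=o(r^2)$. Thus (A.2) cannot be replaced in Theorem B by its average over $p$, the quantity studied in \cite{KLP}.
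\end{example}

\section{Preliminaries}

We use Bishop-Gromov comparison and the continuity of volume under non-collapsing convergence without further comment \cite{BGP}. The first theorem is a special case of the relatively maximum volume theorem of \cite[Section 5]{Li}, together with the volume rigidity of the unit sphere.

\begin{thm}\label{thm.LV}
A point $p$ of an Alexandrov space is regular if and only if $\theta_p(r)\to1$ as $r\to0$. If $X\in\Alex^n(0)$ and $\theta_p(R)=1$, then $B_R(p)$, with its intrinsic metric, is isometric to $B^n_R$.
\end{thm}

\begin{thm}[{\cite[Section 3]{Pet07}}, \cite{OS}]\label{thm.gexp}
Let $X\in\Alex^n(-\delta)$ with $0<\delta\le1$, and let $y\in X$ be regular. Almost every $q\in X$ is joined to $y$ by a unique shortest path, which defines $\log_yq\in T_y=\R^n$. There is a map $\gexp_y\colon\R^n\to X$ with $\gexp_y(\log_yq)=q$ which sends $B_r^n$ onto $B_r(y)$ for every $r$ and is $(1+C\delta)$-Lipschitz on $B_4^n$.
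\end{thm}

\begin{thm}[\cite{Ka}]\label{thm.Ka}
If $X$ has a smoothing, then all iterated spaces of directions of $X$ are homeomorphic to spheres.
\end{thm}

For $q\in X$ and $r>0$, let $d_{q,r}$ be the mean of the distance functions from the points of $B_r(q)$. It is lifted to $M_i$ by choosing $q_i\to q$.

\begin{thm}[\cite{LP}]\label{thm.LP}
Let $M_i$ be a smoothing of $X$, not necessarily compact.
\begin{enumerate}
\item The measures $\scal_{M_i}\cdot\vol$ converge weakly to a locally finite measure $\m_X$.
\item Let $\alpha_i$ and $\beta_i$ be exterior products of $n-2$ differentials of lifts of fixed functions $d_{q,r}$. Then the measures $\langle\Rm(*\alpha_i),*\beta_i\rangle\cdot\vol$ converge weakly.
\item If $X$ is the product of $\R^{n-2}$ and a two-dimensional cone of angle less than $2\pi$, then $\m_X$ gives positive mass to the singular set.
\end{enumerate}
The limits in {\rm(1)} and {\rm(2)} do not depend on the smoothing.
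\end{thm}

\begin{thm}[{\cite[Theorem 1]{FIKLN}}]\label{thm.FIKLN}
There is $c(n)>0$ with the following property. Let $X$ be a compact length space, $0<r<\diam X$ and $0<\delta<c(n)r$. Suppose that every $r$-ball in $X$ has pointed Gromov-Hausdorff distance less than $\delta$ from $B_r^n$. Then there is a closed smooth $n$-manifold $N$ with
$$|\sec_N|\le C\delta r^{-3}\qquad\text{and}\qquad d_{GH}(X,N)\le C\delta r^{-1}\diam X.$$
\end{thm}

\begin{thm}[\cite{Pe}, \cite{Ya}]\label{thm.conv}
Let $N_j$ be a smoothing of a compact space $X$ with uniformly bounded $|\sec|$. Then the injectivity radii of $N_j$ have a positive lower bound, and $X$ is a manifold of bounded curvature. Moreover, all but finitely many terms of any smoothing of $X$ are diffeomorphic to $X$.
\end{thm}

The first part is Cheeger-Gromov compactness. The second is Yamaguchi's fibration theorem in equal dimensions, applied with base $N_j$ for $j$ large. We also need a form of Nikolaev's approximation theorem \cite{Ni}.

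\begin{lem}\label{lem.smooth}
Let $(X,g)$ be a manifold of bounded curvature. There are smooth metrics $g_j$ with uniformly bounded curvature such that $g_j\to g$ in $C^1$ and $\Rm(g_j)\to\Rm(g)$ in $L^1$. If $\Rm(g)$ satisfies a curvature condition $\cC$ almost everywhere, then $\dist(\Rm(g_j),\cC)\to0$ uniformly.
\end{lem}

\begin{proof}
Take a finite atlas with a partition of unity $\chi_k$. Let $g_{k,j}$ be the mollification of $g$ at scale $1/j$ in the $k$-th chart, and set $g_j=\sum_k\chi_kg_{k,j}$. In coordinates, the $(0,4)$-curvature tensor is a constant-coefficient linear expression in $\partial^2g$ plus a continuous function of $(g,\partial g)$. Since $g_{k,j}\to g$ in $C^1$, the tensor $\Rm(g_{k,j})$ differs from the mollification of $\Rm(g)$ by $o(1)$, uniformly. Likewise $\Rm(g_j)=\sum_k\chi_k\Rm(g_{k,j})+o(1)$. Indeed, because $\sum\chi_k=1$, the terms with derivatives of $\chi_k$ involve only $g_{k,j}-g$ and its first derivatives. Thus, up to a uniformly small error, $\Rm(g_j)$ at a point is an average of nearby values of $\Rm(g)$. All the assertions follow.
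\end{proof}

In particular, if $\sec_g\le b$ almost everywhere, then $X$ has curvature $\le b$ in the sense of Alexandrov. This is because the metrics $g_j$ satisfy the comparison with $b+o(1)$ on balls of a fixed radius.

\section{Reverse Bishop inequality and regular points}

In this section we prove (A.1)$\Rightarrow$(A.2). On a manifold with $\sec\ge-\eta$, where $\eta\ge0$, put
$$\sigma=\scal+n(n-1)\eta.$$
Then $\sigma\ge0$ and $\Ric\le\sigma g$.

\begin{lem}\label{lem.angle}
For every $\alpha>0$ there is $\delta=\delta(n,\alpha)>0$ with the following property. Let $M$ be complete with $\sec\ge-\delta$, and let $\theta_p(10)\ge1-\delta$. Then any two shortest paths from a point $x\in B_2(p)\setminus\{p\}$ to $p$ make an angle at most $\alpha$ at $x$.
\end{lem}

\begin{proof}
Suppose that there are counterexamples $(M_i,p_i,x_i)$ with $\delta_i\to0$. Rescale so that $|p_ix_i|=1$. By Bishop-Gromov comparison, $\theta_{p_i}(5)\to1$. By Theorem \ref{thm.LV}, the ball of radius $5$ in any limit space is Euclidean. So there are $z_i$ with $|x_iz_i|\to1$ and $|p_iz_i|\to2$. By Toponogov's theorem, every shortest path from $x_i$ to $p_i$ makes an angle $\pi-o(1)$ with a fixed shortest path from $x_i$ to $z_i$. Any two of them therefore make an angle $o(1)$, a contradiction.
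\end{proof}

\begin{prop}[Reverse Bishop inequality]\label{prop.reverse}
There is $\delta_0=\delta_0(n)>0$ with the following property. Let $M$ be a complete $n$-manifold with $\sec\ge-\eta$. If $\eta R^2\le\delta_0$ and $\theta_p(10R)\ge1-\delta_0$, then
$$1-\theta_p(R)\le C\Big(\eta R^2+\int_{B_{2R}(p)}\frac{\sigma(y)}{|py|^{n-2}}\,dy\Big).$$
\end{prop}

\begin{proof}
We may assume that $R=1$ and $\eta>0$. Put $\rho=|p\,\cdot\,|$, $f=\rho^2/2$ and $\lambda=1+2\eta$. Hessian comparison gives $\Hess f\le(1+\eta\rho^2/3)g$ in the support sense. Hence
$$\mathbf H=n\lambda\cdot\vol-\Delta f$$
is a nonnegative measure on $B_2(p)$. It has bounded density near $p$, where $f$ is smooth. By Lemma \ref{lem.angle}, any two shortest paths from a point of $B_2(p)$ to $p$ make an angle whose cosine is at least $1-\vartheta$. We choose $\delta_0$, and with it $\vartheta$, so small that for $N=n-\frac12$,
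\begin{equation}\label{eq.const}
\big(1-\tfrac32\vartheta\big)N-(n-1)\lambda\ge\tfrac14.
\end{equation}

{\it Step 1: smoothing.} By \cite{GW}, there are smooth functions $u_j\to f$, uniformly near $\overline{B_2(p)}$, with $\Hess u_j\le\lambda g$. Set
$$h_j=\lambda g-\Hess u_j\ge0,\qquad H_j=\tr h_j,\qquad w_j=2u_j-|\nabla u_j|^2.$$
Then $H_j\cdot\vol\to\mathbf H$ weakly on $B_2(p)$. By uniform semiconcavity the gradients $\nabla u_j$ are locally bounded. Moreover, if $x_j\to x$, then each limit of $\nabla u_j(x_j)$ lies in the superdifferential of $f$ at $x$. This set is $\rho(x)$ times the convex hull of the terminal unit vectors of the shortest paths from $p$ to $x$. Its elements have squared norm at least $(1-\vartheta)\rho(x)^2$. Therefore the functions $w_j$ are locally bounded, and
\begin{equation}\label{eq.w}
w_j\to0\ \text{almost everywhere},\qquad w_j\le\vartheta\rho^2+o(1)\ \text{locally uniformly.}
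\end{equation}

{\it Step 2: a differential inequality.} We omit the index $j$. Bochner's formula can be written as
$$\dv\big(\Delta u\,\nabla u-\Hess u(\nabla u)\big)=(\Delta u)^2-|\Hess u|^2-\Ric(\nabla u,\nabla u).$$
Substitute $\Hess u=\lambda g-h$. Since $h\ge0$, we have $|h|^2\le H^2$, and so
\begin{align*}
\dv\big(H\nabla u-h(\nabla u)\big)&=(n-1)\lambda H-\big(H^2-|h|^2\big)+\Ric(\nabla u,\nabla u)\\
&\le(n-1)\lambda H+\sigma|\nabla u|^2.
\end{align*}
Let $\psi\ge0$ be a smooth nonincreasing function which vanishes near $[2,\infty)$, and let $\varphi=-\psi'$. For large $j$, the function $\psi(u)$ has compact support in $B_2(p)$. Integration by parts gives
\begin{equation}\label{eq.test}
\int\varphi(u)\big(H|\nabla u|^2-h(\nabla u,\nabla u)\big)\le\int\psi(u)\big((n-1)\lambda H+\sigma|\nabla u|^2\big).
\end{equation}
We have $h(\nabla u,\nabla u)=(\lambda-1)|\nabla u|^2+\frac12\langle\nabla w,\nabla u\rangle$, and
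$$\int\varphi(u)\langle\nabla w,\nabla u\rangle=\int\varphi(u)wH-\int w\big(\varphi'(u)|\nabla u|^2+n\lambda\varphi(u)\big).$$
The last integral tends to $0$ by dominated convergence. Thus the left side of \eqref{eq.test} equals
$$\int\varphi(u)\big(2u-\tfrac32w\big)H-2\eta\int\varphi(u)|\nabla u|^2+o(1).$$
Let $j\to\infty$ and use \eqref{eq.w}. Writing $\Psi(\rho)=\psi(\rho^2/2)$, we obtain
\begin{equation}\label{eq.Psi}
\int\Big[\big(1-\tfrac32\vartheta\big)(-\rho\Psi')-(n-1)\lambda\Psi\Big]\,d\mathbf H\le\int\Big[2\eta(-\rho\Psi')+\sigma\rho^2\Psi\Big]\,d\vol.
\end{equation}

{\it Step 3: the weight.} Let $\chi\ge0$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[\frac32,\infty)$. Take $\Psi=\chi(\rho)(\rho^2+s^2)^{-N/2}$ and let $s\to0$. Since $N<n$, the function $\rho^{-N}$ is integrable near $p$ for both $\mathbf H$ and $\vol$. So \eqref{eq.Psi} holds for $\Psi=\chi\rho^{-N}$. This weight satisfies $-\rho\Psi'\ge N\Psi$. By \eqref{eq.const},
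\begin{equation}\label{eq.mass}
n\vol B_1(p)-\Delta f\big(B_1(p)\big)\le\mathbf H\big(B_1(p)\big)\le C\Big(\eta+\int_{B_2(p)}\sigma\rho^{\frac52-n}\Big).
\end{equation}

{\it Step 4: summation over scales.} The function $V(r)=\vol B_r(p)$ is locally Lipschitz. Testing $\Delta f$ against functions of $\rho$ shows that $\Delta f(B_r(p))=rV'(r)$ for almost every $r$. The angle condition is invariant under scaling, so \eqref{eq.mass} also applies to $r^{-2}g$ for every $r\le1$. This gives
$$-\Big(\frac{V(r)}{r^n}\Big)'=\frac{nV(r)-rV'(r)}{r^{n+1}}\le C\Big(\eta r+r^{-\frac32}\int_{B_{2r}(p)}\sigma\rho^{\frac52-n}\Big).$$
Integrate over $0<r<1$, and use $\int_{\rho/2}^1r^{-3/2}\,dr\le C\rho^{-1/2}$.
\end{proof}

The estimate is linear in the curvature, and so it passes to weak limits.

\begin{cor}\label{cor.limit}
Let $M_i$ be a smoothing of $X$ with $\sec_{M_i}\ge-\eta_i$, where $\eta_i\to\eta$. Put $\nu=\m_X+n(n-1)\eta\cdot\vol\ge0$. If $\eta R^2<\delta_0$ and $\theta_p(10R)>1-\delta_0$, then
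$$1-\theta_p(R)\le C\Big(\eta R^2+\int_{B_{3R}(p)}|py|^{2-n}\,d\nu(y)\Big).$$
\end{cor}

\begin{proof}
Let $p_i\to p$. For small $s>0$ and large $i$, Proposition \ref{prop.reverse} applies at every $q\in B_s(p_i)$. We average it over $q$. Volume comparison gives $\vol B_s(p_i)\ge s^n/C$ and $\int_{B_{3s}(y)}|qy|^{2-n}\,dq\le Cs^2$. Considering the cases $|p_iy|\ge2s$ and $|p_iy|<2s$, we see that the mean of $|qy|^{2-n}$ over $q$ is at most $C\max\{s,|p_iy|\}^{2-n}$. This majorant is bounded and continuous. Hence Theorem \ref{thm.LP}(1) gives
$$1-\frac{\vol B_{R+s}(p)}{\omega_nR^n}\le C\Big(\eta R^2+\int_{B_{3R}(p)}\max\{s,|py|\}^{2-n}\,d\nu(y)\Big).$$
Now let $s\to0$.
\end{proof}

\begin{lem}[Regular points]\label{lem.regular}
In the setting of Corollary \ref{cor.limit}, if $\nu(B_r(x))=o(r^{n-2})$ as $r\to0$, then $x$ is regular.
\end{lem}

\begin{proof}
Let $\mathcal Z$ be the class of spaces $Z$ with $\m_Z=0$ which have a smoothing whose lower curvature bounds tend to $0$. We first check that $T_xX\in\mathcal Z$. Take $r_j\to0$ and $x_i\to x$. Choose $i=i(j)$ so large that $(r_j^{-1}M_i,x_i)\to T_xX$ and
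$$r_j^{2-n}\int_{B_{Lr_j}(x_i)}\sigma\le r_j^{2-n}\nu\big(B_{2Lr_j}(x)\big)+\frac1j\qquad\text{for }L=1,\dots,j.$$
The left side is the integral of $\sigma$ over the $L$-ball in the rescaled metric. It tends to $0$ for each $L$, so $T_xX\in\mathcal Z$. The same argument shows that $\mathcal Z$ is closed under taking tangent cones. By Corollary \ref{cor.limit} and Theorem \ref{thm.LV}, a space in $\mathcal Z$ is flat near each of its regular points.

Suppose that $x$ is not regular. Among the non-Euclidean iterated tangent cones at $x$, choose $Z=\R^k\times\mathrm{Cone}(\Sigma)$ with $k$ maximal. At a point outside $\R^k\times\{o\}$, the tangent cone splits off $\R^{k+1}$, so it is Euclidean. Thus $Z$ is flat outside $\R^k\times\{o\}$. By Theorem \ref{thm.Ka}, $\Sigma$ is homeomorphic to a sphere of dimension $n-k-1$.

If this dimension is $0$, then $Z=\R^n$. If it is at least $2$, then $\Sigma$ is simply connected and locally isometric to the unit sphere, so again $Z=\R^n$. If it is $1$, then $\m_Z=0$ and Theorem \ref{thm.LP}(3) force $\Sigma$ to have length $2\pi$. Each case contradicts the choice of $Z$.
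\end{proof}

\begin{proof}[{\bf Proof of (A.1)$\Rightarrow$(A.2)}]
Take $\eta=|\kappa|$. By (A.1), $\nu\le S'\cdot\vol$ for some $S'$. So every point of $X$ is regular, by Lemma \ref{lem.regular}. By compactness and Bishop-Gromov comparison, there is $R_0>0$ such that Corollary \ref{cor.limit} applies for all $p\in X$ and $R\le R_0$. It gives $1-\theta_p(R)\le C(\eta+S')R^2$. For $R>R_0$, (A.2) is trivial once $\Lambda\ge R_0^{-2}$.
\end{proof}

\section{Linear Lipschitz-Volume stability and bounded curvature}

A $1$-Lipschitz map which loses volume $\delta$ can distort distances by about $\delta^{1/n}$, since it may collapse a small ball. The next lemma improves this to $C\delta$ for the gradient exponential map. It uses the volume bound at all nearby centers.

\begin{lem}[Linear stability]\label{lem.linear}
Let $X\in\Alex^n(-\delta)$ with $0<\delta\le1$, and let $p\in X$. Suppose that every $y\in B_2(p)$ is regular and satisfies $\theta_y(4)\ge1-\delta$. Then for all $\alpha,\beta\in B_1^n$,
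$$\Big|\,|\gexp_p\alpha\ \gexp_p\beta|-|\alpha-\beta|\,\Big|\le C\delta.$$
\end{lem}

\begin{proof}
We may assume that $\delta$ is small. The upper bound on the distance is part of Theorem \ref{thm.gexp}. For the lower bound we construct an almost linear function on $X$ whose Lipschitz constant is $1+O(\delta)$.

Let $y\in B_2(p)$. For a Borel set $A\subset B_4^n$, we have $\log_y^{-1}(A)\subset\gexp_y(A)$. So on $B_4^n$ the measure $(\log_y)_*\vol$ is at most $1+C\delta$ times Lebesgue measure. Its total mass there is at least $(1-\delta)\vol B^n_4$. Hence, for every bounded Borel function $F$ vanishing outside $B_4^n$,
\begin{equation}\label{eq.TV}
\int_XF(\log_yq)\,dq=\int_{\R^n}F+O(\delta)\sup|F|.
\end{equation}

Write $E=B_1(p)$ and $\xi(q)=\log_pq$. Let $\alpha\in B_1^n$ and $a=\gexp_p\alpha$. We claim that
\begin{equation}\label{eq.L1}
\int_E\big|\,|aq|-|\alpha-\xi(q)|\,\big|\,dq\le C\delta.
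\end{equation}
Put $\zeta(t)=(3-t)_+$, and consider the function $\zeta(|aq|)-\zeta(|\alpha-\xi(q)|)$ of $q$. It vanishes outside $B_4(p)$, and it is at least $-C\delta$ by Theorem \ref{thm.gexp}. By Bishop's inequality at $a$, the integral of its first term is at most $\int_{\R^n}\zeta(|x|)\,dx+C\delta$. By \eqref{eq.TV}, the integral of its second term is at least $\int_{\R^n}\zeta(|x|)\,dx-C\delta$. Therefore its $L^1$-norm is at most $C\delta$. On $E$, both arguments of $\zeta$ are less than $3$, and \eqref{eq.L1} follows.

Fix a unit vector $e\in\R^n$. Let $c=\int_{B_1^n}x_1^2\,dx$, and define
$$G(y)=-\frac1{2c}\int_E\langle\xi(q),e\rangle\,|yq|^2\,dq.$$
By \eqref{eq.L1} and \eqref{eq.TV},
\begin{equation}\label{eq.G}
G(\gexp_p\alpha)=-\frac1{2c}\int_{B_1^n}\langle x,e\rangle|\alpha-x|^2\,dx+O(\delta)=\langle\alpha,e\rangle+O(\delta).
\end{equation}

Now let $y\in B_2(p)$, and let $v$ be the unit direction of a geodesic issuing from $y$. Choose $\mu\in B_2^n$ with $\gexp_y\mu=p$. By \eqref{eq.TV}, $\int_E\langle\xi,e\rangle=O(\delta)$. So the first variation formula gives
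\begin{align*}
d_yG(v)&=\frac1c\int_E\langle\xi(q),e\rangle\langle\log_yq-\mu,v\rangle\,dq+O(\delta)\\
&\le\frac1{2c}\int_E\langle\xi(q),e\rangle^2\,dq+\frac1{2c}\int_E\langle\log_yq-\mu,v\rangle^2\,dq+O(\delta).
\end{align*}
The first integral is $c+O(\delta)$ by \eqref{eq.TV}. For the second, note that $E$ contains the set $E'=\{q:|\log_yq-\mu|<1-C\delta\}$, by Theorem \ref{thm.gexp}. We have $\vol E'\ge\omega_n-C\delta$ by \eqref{eq.TV}, and $\vol E\le\omega_n+C\delta$ by Bishop's inequality. We may thus replace $E$ by $E'$, and \eqref{eq.TV} shows that the second integral is also $c+O(\delta)$. Hence $d_yG(v)\le1+C\delta$.

A shortest path from $b=\gexp_p\beta$ to $a=\gexp_p\alpha$ stays in $B_2(p)$. By \eqref{eq.G},
$$\langle\alpha-\beta,e\rangle\le G(a)-G(b)+C\delta\le|ab|+C\delta.$$
Since $e$ is arbitrary, the lemma follows.
\end{proof}

\begin{proof}[{\bf Proof of Theorem B}]
Let $X\in\Alex^n(\kappa)$ satisfy (A.2) with $\Lambda>0$. Every point of $X$ is regular, by Theorem \ref{thm.LV}. Put $\Lambda'=16\Lambda+|\kappa|$. For small $r$, apply Lemma \ref{lem.linear} to $r^{-1}X$ with $\delta=\Lambda'r^2$. Since $\gexp_p$ maps balls onto balls, every $r$-ball in $X$ is $C\Lambda'r^3$-close to $B^n_r$. By Theorem \ref{thm.FIKLN}, there are closed $n$-manifolds $N_r$ with $|\sec|\le C\Lambda'$ which converge to $X$ as $r\to0$. As $X$ has dimension $n$, Theorem \ref{thm.conv} applies.
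\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm.main} and Theorem A}]
We have proved (A.1)$\Rightarrow$(A.2)$\Rightarrow$(A.3). Assume (A.3). The metrics $g_j$ of Lemma \ref{lem.smooth} form a second smoothing of $X$, which has uniformly bounded curvature. So (1) follows from Theorem \ref{thm.conv}. Since $\Rm(g_j)\to\Rm_X$ in $L^1$, the limits in Theorem \ref{thm.LP} are the measures computed from $\Rm_X$. This gives (2), and hence (A.1).

We turn to (3). The injectivity radii of $g_j$ are bounded below, so short geodesics in $X$ are unique and extendable. Angles between shortest paths in $M_i$ which converge to such geodesics therefore converge as well. Fix $x\in X$. Choose nearby points $q_1,\dots,q_n$ in linearly independent directions from $x$, and let $r$ be small. The gradients of the functions $d_{q_k,r}$ form a continuous frame near $x$. The Gram matrices of the gradients of their lifts converge uniformly there.

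Apply the Gram-Schmidt process to these frames. Its coefficients converge uniformly. Also $|\Rm_{M_i}|\le C(\scal_{M_i}+C|\kappa|)$ is bounded in $L^1$. Thus Theorem \ref{thm.LP}(2) shows that the components of $\Rm_{M_i}$ in the resulting orthonormal frames converge weakly to those of $\Rm_X$.

Write $\cC$ as a countable intersection of half-spaces $\{\ell\le c\}$. For each of them,
$$\ell(\Rm_{M_i})\le c+|\ell|\dist(\Rm_{M_i},\cC).$$
In the weak limit, $\ell(\Rm_X)\le c$ almost everywhere near $x$. This proves (3).

Finally, (2) and (3) give $\scal_X\le S$ and $\sec_X\ge\kappa$ almost everywhere. In any orthonormal frame, $\scal-n(n-1)\kappa=2\sum_{k<l}(K_{kl}-\kappa)$ is a sum of nonnegative terms. Hence $\sec_X\le\bar\kappa$ almost everywhere. The remark after Lemma \ref{lem.smooth} finishes the proof.
\end{proof}

\section{Applications}

\begin{proof}[{\bf Proof of Corollary \ref{cor.scale}}]
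Suppose that there are counterexamples $M_i\in\mathcal M$ with scales $r_i\to0$. We may assume that they form a smoothing of a space $X$. Put $\sigma_i=\scal_{M_i}-n(n-1)\kappa\ge0$ and $S_0=S-n(n-1)\kappa$. Let $Q_i$ be the ratio of the largest to the smallest volume of an $r_i$-ball in $M_i$. For a Borel set $U\subset M_i$, Fubini's theorem gives
$$\int_U\sigma_i(y)\vol B_{r_i}(y)\,dy\le\int_{B_{r_i}(U)}\int_{B_{r_i}(x)}\sigma_i\,dx\le S_0\int_{B_{r_i}(U)}\vol B_{r_i}(x)\,dx.$$
Thus $\int_U\sigma_i\le Q_iS_0\vol B_{r_i}(U)$. The ratios $Q_i$ are bounded by Bishop-Gromov comparison, so (A.1) holds with some constant. Then (A.2), volume convergence and Bishop-Gromov comparison show that $Q_i\to1$. Hence (A.1) holds with the constant $S$. By Theorem \ref{thm.main} and Lemma \ref{lem.smooth}, $M_i$ carries the required metric for large $i$, a contradiction.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{cor.pinch}}]
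Let $\cC=\{a\le\sec\le b\}$. Suppose that a curvature tensor has $a-e\le\sec\le b+e$ with $e>0$. Contracting it towards the tensor of constant curvature $(a+b)/2$, by the factor $(b-a)/(b-a+2e)$, shows that its distance from $\cC$ is at most $Ce$. So a convergent sequence of counterexamples satisfies $\int\dist(\Rm,\cC)\to0$. It also satisfies (A.1), since $\scal\le n(n-1)K_{\max}$. Theorem \ref{thm.main} and Lemma \ref{lem.smooth} give a contradiction.
\end{proof}

\begin{cor}\label{cor.classical}
There is $\epsilon=\epsilon(n,\kappa,D,v)>0$ such that the following hold for $M\in\mathcal M$.
\begin{enumerate}
\item If $M$ is simply connected and $\int_M(K_{\max}-4)_++(1-K_{\min})_+<\epsilon$, then $M$ is diffeomorphic to a compact rank one symmetric space.
\item If $\int_M(K_{\max})_+<\epsilon$, then $M$ is aspherical.
\end{enumerate}
\end{cor}

\begin{proof}
Petersen and Tao \cite{PT} proved the conclusion of (1) for simply connected manifolds with $1-\delta(n)\le\sec\le4+\delta(n)$. So (1) follows from Corollary \ref{cor.pinch}. In (2), a limit of counterexamples has curvature $\le0$ by Theorem \ref{thm.main}. It is aspherical by the Cartan-Hadamard theorem, and it is diffeomorphic to almost all terms of the sequence.
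\end{proof}

We now prove Theorem C. We need the inequality $\vol\le\pi^2\chi/6$ of \cite{VE} together with its remainder terms, so we include a derivation. The inequality itself is not new. The new step is the use of Theorem A near equality.

Let $M^4$ be closed with $\sec\ge1$, and write $s=\scal$. For a local orientation, the curvature operator on $\Lambda^+\oplus\Lambda^-$ has diagonal blocks $A_\pm=s/12+W^\pm$. Its off-diagonal block $B$ represents the traceless Ricci tensor. The Chern-Gauss-Bonnet formula reads
\begin{equation}\label{eq.GB}
8\pi^2\chi(M)=\int_M|A_+|^2+|A_-|^2-2|B|^2.
\end{equation}
Let $\mu_\pm$ be the sum of the two smallest eigenvalues of $A_\pm$. The functions
$$\mu=\min\{\mu_+,\mu_-\},\qquad\tau=(1-\mu/2)_+,\qquad e=s-12-12\tau$$
do not depend on the orientation. The next lemma uses Thorpe's trick to bound $B$, as in \cite{BKM}.

\begin{lem}\label{lem.alg}
We have $e\ge0$, $|B|^2\le e(e+6\tau)$ and
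$$|A_+|^2+|A_-|^2-2|B|^2\ge\tfrac{24}5+e+30\big(\tau+\tfrac15\big)^2.$$
If $e=0$ and $\tau=1$ at a point, then $B=0$ and exactly one of $W^\pm$ vanishes there.
\end{lem}

\begin{proof}
By Thorpe's trick (see \cite{BKM}), $\Rm-I+t*$ is positive semidefinite for some $t\in\R$. Choose the orientation so that $t\ge0$. The diagonal blocks of this operator are $P=A_+-1+t$ and $Q=A_--1-t$. Let their eigenvalues be $x_1\ge x_2\ge x_3\ge0$ and $y_1\ge y_2\ge y_3\ge0$. In bases where $B$ is diagonal, $B_{kk}^2\le P_{kk}Q_{kk}$. The diagonal of a symmetric matrix is a convex combination of permutations of its eigenvalues. Hence $|B|^2\le\sum x_ky_k$ by the rearrangement inequality.

Since $\mu_-\ge2$ and $\tr A_\pm=s/4$, we have
$$\tau=\Big(t-\frac{x_2+x_3}2\Big)_+\le t,\qquad e=4\tr Q+12(t-\tau),\qquad\tr P=\tr Q+6t.$$
This gives $e\ge0$ and $|B|^2\le\tr P\tr Q\le e(e+6\tau)$. Put $d_k=x_k-y_k$, so that $\sum d_k=6t$. Expanding the squares, we find
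$$|A_+|^2+|A_-|^2-2|B|^2\ge6+(s-12)+\sum d_k^2-6t^2.$$
It remains to show that $\sum d_k^2-6t^2\ge30\tau^2$. This is clear if $\tau=0$. If $\tau>0$, then $d_2+d_3\le2(t-\tau)$, and so
$$\sum d_k^2-6t^2\ge(4t+2\tau)^2+2(t-\tau)^2-6t^2=12t^2+12t\tau+6\tau^2\ge30\tau^2.$$
Finally, if $e=0$ and $\tau=1$, then $t=1$, $Q=0$ and $x_2=x_3=0$. So $A_+$ has eigenvalues $6,0,0$, and $A_-=2I$.
\end{proof}

From now on, integrals and norms on $M^4$ refer to the volume measure normalized to have mass $1$.

\begin{lem}\label{lem.sob}
If $M^4$ is closed, $\Ric\ge3$ and $\diam M\le\pi/2$, then
$$\|u\|_4^2\le\|u\|_2^2+k\|\nabla u\|_2^2,\qquad\text{where } k=\frac1{2.42}<\frac5{12}.$$
\end{lem}

\begin{proof}
On the unit sphere this inequality holds with $k=\frac12$ \cite{Au}. By symmetrization (see \cite{BBG}), it suffices to show that the isoperimetric profile of $M$ is at least $1.1\,I$, where $I$ is the profile of $\mathbb S^4$. A cap of radius $x$ has measure $V(x)=\frac14(1-\cos x)^2(2+\cos x)$ and perimeter $\frac34\sin^3x$. It follows that $I=\frac34J^{3/2}$, where $J(v)\ge0$ is determined by
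$$J^2(3+J)=16v(1-v).$$

For $\xi\in[0,\pi/2]$, put $a=V(\xi)$, $b=V(\pi/2-\xi)$ and $m=1-a-b$. By \cite[Corollary 1.4]{Mi}, the profile of $M$ at $v$ is at least $\inf_\xi I(a+mv)/m$. (For non-orientable $M$, see also \cite{CM}.) Let
$$E=\sqrt{ab}+\sqrt{(1-a)(1-b)}\le1.$$
For $v'=a+mv=a(1-v)+(1-b)v$, the Cauchy-Schwarz inequality gives $v'(1-v')\ge E^2v(1-v)$. Hence $J(v')\ge EJ(v)$, and it is enough to prove $E^3\ge1.21m^2$.

Put $z=\cos\xi+\sin\xi-1\in[0,\sqrt2-1]$. A computation gives
$$m=\frac{3(1+z)+(1+z)^3}8,\qquad\sqrt{ab}=\frac{z^2}8\sqrt{(2+\cos\xi)(2+\sin\xi)}\ge0.3z^2.$$
By convexity, $0.5\le m\le0.5+0.93z$. Also $\sqrt m\ge0.4+0.6m$ on $[0.5,1]$. Therefore
$$1.21m-\sqrt m\le0.57z-0.095\le0.9z^2.$$
Since $E\ge\sqrt m+0.3z^2$, we get $3E\ge2\sqrt m+1.21m$. The inequality of arithmetic and geometric means now gives $E^3\ge1.21m^2$.
\end{proof}

\begin{proof}[{\bf Proof of Theorem C}]
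Suppose that $M_i$ have $\sec\ge1$ and $\vol M_i>(\pi^2/6-1/i)\chi(M_i)$, and that none is diffeomorphic to $\mathbb S^4$, $\mathbb{RP}^4$ or $\mathbb{CP}^2$. Their fundamental groups are finite, so $\chi(M_i)\ge1$ and the sequence does not collapse. Pass to a limit $X$.

{\it Step 1: $e\to0$ in $L^1$ and $\tau\to1$ in $L^2$.} A manifold with $\sec\ge1$ and diameter greater than $\pi/2$ is a twisted sphere \cite{GS}. In dimension four it is diffeomorphic to $\mathbb S^4$ \cite{Ce}. So Lemma \ref{lem.sob} applies to $M_i$.

Chen and Zhu \cite{CZ} proved that a closed $4$-manifold with finite fundamental group is diffeomorphic to $\mathbb S^4$ or $\mathbb{RP}^4$ if the operator $-\Delta+\mu$ is positive. (In that case a conformal metric has positive isotropic curvature.) Hence on $M_i$ there is a function $u$ with $\|u\|_2=1$ and $\int|\nabla u|^2+\mu u^2\le0$. Put $\gamma=\|\nabla u\|_2^2$ and $T=\|\tau+\frac15\|_2$. Using $\mu\ge2-2\tau$, H\"older's inequality and Lemma \ref{lem.sob}, we get
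\begin{equation}\label{eq.T}
\tfrac65\big(1+\tfrac5{12}\gamma\big)\le\int\big(\tau+\tfrac15\big)u^2\le T\|u\|_4^2\le T(1+k\gamma).
\end{equation}
In particular $T\ge\frac65$. By \eqref{eq.GB} and Lemma \ref{lem.alg},
$$48+o(1)\ge\frac{8\pi^2\chi(M_i)}{\vol M_i}\ge\frac{24}5+30T^2+\int e\ge48+\int e.$$
Thus $\int e\to0$ and $T\to\frac65$. Since $k<\frac5{12}$, \eqref{eq.T} gives $\gamma\to0$. Then $\|u^2-1\|_2^2=\|u\|_4^4-1\to0$, and \eqref{eq.T} shows that $\int(\tau+\frac15)\to\frac65$. Together with $T\to\frac65$, this gives $\|\tau-1\|_2\to0$.

{\it Step 2: the limit is smooth.} By Step 1 and Lemma \ref{lem.alg}, $s\to24$ and $B\to0$ in $L^1$. So $\int|\Ric-6g|\to0$, and (A.1) holds. Apply Theorem \ref{thm.main} with the conditions $\{\Ric=6g\}$ and $\{\sec\ge1\}$. It shows that $X$ is a manifold of bounded curvature which satisfies both conditions almost everywhere, and that $X$ is diffeomorphic to $M_i$ for large $i$. By elliptic regularity in harmonic coordinates, $X$ is a smooth Einstein manifold. Moreover $\vol X\ge\pi^2\chi(X)/6$.

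{\it Step 3: the limit is $\mathbb{CP}^2$.} Step 1 applies to the constant sequence $X$, and gives $e\equiv0$ and $\tau\equiv1$. By Lemma \ref{lem.alg}, each point of $X$ has a unique orientation for which $W^-=0$ and $W^+\ne0$. Hence $X$ is an oriented self-dual Einstein manifold of positive scalar curvature which is not round. By Hitchin's theorem \cite[13.30]{Be}, $X$ is $\mathbb{CP}^2$ with the Fubini-Study metric. This contradicts the choice of $M_i$.
\end{proof}

\end{document}
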